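\documentclass{amsart}
\usepackage{amssymb, amsmath, mathrsfs}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon}
\newcommand{\smin}{\smallsetminus}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\sH}{\mathscr H}
\newcommand{\GTh}{\widehat{\mathrm{GT}}}
\newcommand{\GTp}{\mathrm{GT}_p}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{The $p$-adic Grothendieck--Teichm\"uller group is a Galois group}
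\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H30, 14G32, 14G22, 55R80}

\begin{abstract} We show that Andr\'e's $p$-adic Grothendieck--Teichm\"uller group is the absolute Galois group of $\QQ_p$, for every prime $p$. The proof begins by lifting automorphisms from the configuration space of a curve to that of a covering curve.
\end{abstract}
\maketitle

\section{Introduction} \label{sec-intro}
Let $X=\PP^1\smin\{0,1,\infty\}$, a curve over $\Qb$. The absolute Galois group $G_\QQ$ acts faithfully by outer automorphisms on the \'etale fundamental group $\pi(X)$; see \cite{Belyi}. Its image lies in the Grothendieck--Teichm\"uller group $\GTh$ of Drinfeld \cite{Drinfeld, Ihara}. Roughly speaking, $\GTh$ consists of the outer automorphisms of $\pi(X)$ which extend to the ordered configuration space of two points in $X$. Whether $G_\QQ=\GTh$ is an open question. Its pro-unipotent analogue, the Deligne--Drinfeld conjecture, was proved recently \cite{OpenAI, Willwacher, Hirose}.

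The question has a local form, which goes back to Andr\'e \cite{Andre}. Fix a prime $p$ and an embedding $\Qb\subset\CC_p$, and let $G_p=\Gal(\Qb_p/\QQ_p)\subset G_\QQ$. The tempered fundamental group $\pi^\tp(X)$ is a topological group with profinite completion $\pi(X)$. Besides the finite covers of $X$, it records the topological covering spaces of their Berkovich analytifications over $\CC_p$. Let
\[ \GTp\subset\GTh \]
consist of the elements which are induced by automorphisms of $\pi^\tp(X)$. (Andr\'e's own definition involves higher dimensional moduli spaces. Mochizuki and Tsujimura \cite{MT} showed that it gives the same group.) Andr\'e proved that $G_\QQ\cap\GTp=G_p$, and this leaves the question whether $G_p=\GTp$. The strongest earlier result known to us is due to Tsujimura \cite{Tsujimura}, who constructed a retraction $\GTp\to G_p$. Here we answer the question.

Our starting point is the paper \cite{BW}, in which Boavida de Brito and Weiss lift maps between configuration categories of manifolds to covering spaces. Their method has three parts. Configurations upstairs with a prescribed pattern of coincidences downstairs form a covering space of a configuration space downstairs, and so maps can be lifted on these strata. The strata are then put back together. Finally, near a single point the cover looks like the base, so that localized configurations do not notice the change. In \cite{BWtorus} they apply this to a tower of self-coverings of a torus. We apply it to a tower of Belyi maps, and find that an element of $\GTh$ still makes sense after any number of points have been removed from the line. With so many punctures at our disposal, a little $p$-adic analysis is enough to recover the rational functions on all covers of $X$.

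\subsection{Statement of results}
Let $W\to X$ be a connected finite \'etale Galois cover. Call a subgroup of $\Gal(W/X)$ \emph{elliptic} if it has a fixed point in the Berkovich space $W^\an$. Equivalently, it stabilizes an irreducible component or a node of the stable reduction of $W$, with the cusps as marked points. An automorphism $\sigma$ of $\pi(X)$ takes $W$ to another cover $W'$ and induces an isomorphism $\Gal(W/X)\to\Gal(W'/X)$. We say that $\sigma$ \emph{respects elliptic subgroups} if, for every $W$, this isomorphism gives a bijection between the elliptic subgroups on the two sides. The condition depends only on the outer class of $\sigma$.

\begin{thm} \label{thm-main} For every prime $p$ we have $\GTp=G_p$. More precisely, the following are equivalent for $\sigma\in\GTh$:
\begin{itemize}
\item[(a)] $\sigma\in G_p$;
\item[(b)] $\sigma\in\GTp$;
\item[(c)] $\sigma$ respects elliptic subgroups.
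\end{itemize}
\end{thm}

In particular Tsujimura's retraction is an isomorphism. For the moduli spaces $M_{0,n}$ of $n$ ordered points on a projective line, no mention of $\GTh$ is needed.

\begin{cor} \label{cor-main} For $n\ge5$, the image of $\Out\,\pi^\tp(M_{0,n})\to\Out\,\pi(M_{0,n})$ is $G_p\times\Sigma_n$.
\end{cor}

By Chebotarev's theorem, it also follows that $G_\QQ$ is the closure in $\GTh$ of the union of the groups $\GTp$, taken over all $p$ and all embeddings $\Qb\subset\CC_p$. We do not decide whether this closure is all of $\GTh$.

\medskip
The sections are arranged as follows. The theorem of \cite{BW} does not apply to profinite completions, so in sections~\ref{sec-inertia} and~\ref{sec-lifting} we carry out its method in the case that we need, two points on a curve. The outcome, proposition~\ref{prop-lift}, is in substance Tsujimura's combinatorial Belyi cuspidalization \cite{Tsujimura}, and lemma~\ref{lem-sync} is a simple case of the tripod synchronization of Hoshi and Mochizuki \cite{HM}. Section~\ref{sec-tower} iterates the lifting. In section~\ref{sec-support} we extract from (c) a statement about the places where cyclic covers fail to split, and in section~\ref{sec-zeros} we use it to show that $\sigma$ preserves the zeros of certain differential forms. The connection between splitting radii and such zeros is due to Lepage \cite{Lepage}, and the idea of recovering a curve from its Hodge--Tate differentials comes from Mochizuki \cite{Mochizuki}. In section~\ref{sec-functions} we pass from zeros to values. This first reproduces Tsujimura's retraction, and then takes the new step from the line to covers of arbitrary genus.

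\section{Inertia and two-point configurations} \label{sec-inertia}
Varieties are defined over $\Qb$. The \'etale fundamental group $\pi(V)$ is unchanged by extension of scalars to $\CC$ or $\CC_p$. Homomorphisms of fundamental groups are understood up to inner automorphisms, except where we normalize them.

All our affine curves $Y$ have at least three cusps. Then any two cusps have inertia generators which belong to a basis of the free profinite group $\pi(Y)$. It follows that each inertia subgroup is its own normalizer, and that distinct inertia subgroups intersect trivially \cite[Thm.~9.1.12]{RZ}. So a cusp can be recognized from any nontrivial subgroup of one of its inertia subgroups.

Let $M=\{(x_1,x_2)\in X\times X\mid x_1\ne x_2\}$, and let $\pr\co M\to X$ be the first projection. Since $M=M_{0,5}$, the group $\Sigma_5$ acts on $M$ by permuting the labels $0,1,\infty,x_1,x_2$. The compactification $\overline M$ is the blow-up of $\PP^1\times\PP^1$ at $(0,0)$, $(1,1)$ and $(\infty,\infty)$. It has ten boundary divisors, one for each pair of labels. They are the six curves $x_i=s$ with $s\in\{0,1,\infty\}$, the diagonal $\Delta$, and the three exceptional curves. For such a divisor $D$, let $D^\circ\cong X$ be the part which lies on no other boundary divisor. Let $I_D\subset N_D\subset\pi(M)$ be its inertia and decomposition subgroups, which are defined up to simultaneous conjugation.

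\begin{defn} An automorphism of $\pi(M)$ is \emph{inertial} if it takes each $I_D$ onto a conjugate of $I_D$.
\end{defn}

We regard $\GTh$ as a subgroup of $\Out\,\pi(X)$. The following two properties of an element $\sigma\in\GTh$ are all that we use. The first is part of the definition, and for the second see \cite{HS}.
\begin{itemize}
\item[(G1)] There is $\lambda\in\Zh^\times$ such that $\sigma$ takes every element of an inertia subgroup of $\pi(X)$ to a conjugate of its $\lambda$-th power.
\item[(G2)] There is an inertial automorphism of $\pi(M)$ which induces $\sigma$ through $\pr$.
\end{itemize}

\begin{lem} \label{lem-sync} \emph{(i)} The group $N_D$ is the normalizer of $I_D$, and $N_D/I_D=\pi(D^\circ)$.

\emph{(ii)} An inertial automorphism $\alpha$ induces one and the same $\bar\alpha\in\Out\,\pi(X)$ through each of the maps $\pr\circ g$, where $g\in\Sigma_5$. It also induces $\bar\alpha$ on $N_D/I_D$, for every $D$ and every isomorphism $D^\circ\cong X$. In particular $\bar\alpha$ commutes with the outer action of $\mathrm{Aut}(X)=\Sigma_3$.
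\end{lem}

\proof The kernel $K$ of $\pr_*$ is the fundamental group of a fiber of $\pr$, a line with four punctures. Its inertia subgroups are the conjugates of the $I_D$, where $D$ belongs to a pair of labels $\{x_2,s\}$. They generate $K$, so $\alpha(K)=K$.

Let $D$ be one of these four divisors. Then $\pr$ extends over $D^\circ$ and maps it isomorphically to $X$. Hence $N_D/I_D$, which is a quotient of $\pi(D^\circ)$, maps isomorphically to $\pi(X)$. The normalizer of $I_D$ contains $N_D$ and meets $K$ in $I_D$, so it equals $N_D$. By symmetry, (i) holds for all divisors. We also see that $\alpha$ induces the same outer automorphism on $\pi(D^\circ)$ and on $\pi(X)$.

By symmetry again, $\alpha$ induces some $\alpha_g\in\Out\,\pi(X)$ through each $\pr\circ g$. The transposition $(x_2\,s)$ fixes the divisor $\{x_2,s\}$ pointwise. So $\pr\circ g$ and $\pr\circ(x_2\,s)g$ restrict to the same isomorphism from some $D^\circ$ to $X$, and therefore $\alpha_g=\alpha_{(x_2\,s)g}$. These transpositions generate $\Sigma_5$. Finally, every isomorphism $D^\circ\to X$ is the restriction of some $\pr\circ g$. \qed

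\begin{defn} Let $Z\to X$ be a connected finite \'etale cover, given by an open subgroup $\pi(Z)\subset\pi(X)$. Choose a representative of $\sigma\in\GTh$. The \emph{transform} $Z'\to X$ is the cover given by $\sigma(\pi(Z))$, and the restriction $\pi(Z)\to\pi(Z')$ of $\sigma$ is called a \emph{lift} of $\sigma$.
\end{defn}

By (G1), a lift matches the cusps of $Z$ with those of $Z'$ and preserves their ramification indices. Hence $Z$ and $Z'$ have the same genus. If the inertia subgroups are identified with $\Zh(1)$, then the lift acts on them as multiplication by $\lambda$.

\section{Lifting across a Belyi map} \label{sec-lifting}
By a \emph{Belyi map} we mean a nonconstant $\beta\co\PP^1\to\PP^1$ which is unramified over $X$ and takes $\{0,1,\infty\}$ into itself. Then $U=\beta^{-1}(X)$ has two maps to $X$, the cover $\beta$ and the inclusion $j$.

Fix $\sigma\in\GTh$. Let $\beta'\co U'\to X$ be the transform of $\beta$, with lift $\varphi\co\pi(U)\to\pi(U')$. The curve $U'$ has genus zero. Choose the coordinate on it so that the cusps matched with $0,1,\infty$ are again $0,1,\infty$. This gives an inclusion $j'\co U'\to X$. The kernels of $j_*$ and $j'_*$ are normally generated by the inertia subgroups of the remaining cusps. Therefore we have a commutative diagram
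\[
\xymatrix@C=34pt@R=18pt{
\pi(X) \ar[d]_-\sigma & \pi(U) \ar[l]_-{\beta_*} \ar[r]^-{j_*} \ar[d]^-\varphi & \pi(X) \ar[d]^-{\sigma[\beta]} \\
\pi(X) & \pi(U') \ar[l]_-{\beta'_*} \ar[r]^-{j'_*} & \pi(X)
}
\]
which defines $\sigma[\beta]\in\Out\,\pi(X)$.

\begin{prop} \label{prop-lift} For every Belyi map $\beta$ we have $\sigma[\beta]=\sigma$.
\end{prop}

\proof \emph{Lifting on the open stratum.} Let $\alpha$ be inertial with $\bar\alpha=\sigma$. The two projections give a surjection $\pi(M)\to\pi(X)\times\pi(X)$. Choose base points so that it takes $N_\Delta$ onto the diagonal subgroup, and adjust $\alpha$ by an inner automorphism so that $\alpha(I_\Delta)=I_\Delta$. By lemma~\ref{lem-sync}, $\alpha$ then preserves $N_\Delta$, and so it induces the same representative of $\sigma$ on both factors. Use this representative to define $\varphi$. The variety
\[ M_\beta=\{(x_1,x_2)\in U\times U\mid \beta(x_1)\ne\beta(x_2)\} \]
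is a finite \'etale cover of $M$, and $\pi(M_\beta)$ is the preimage of $\pi(U)\times\pi(U)$. Hence $\alpha$ restricts to an isomorphism
\[ \alpha_\beta\co\pi(M_\beta)\lra\pi(M_{\beta'}) \]
which covers $\varphi\times\varphi$.

\emph{Putting the other strata back.} Consider the normalization of $\overline M$ in $M_\beta$. The inertia and decomposition subgroups of its boundary divisors are obtained by intersecting those of $\pi(M)$ with $\pi(M_\beta)$. So $\alpha_\beta$ takes them to inertia and decomposition subgroups of $\pi(M_{\beta'})$. There are three kinds of divisors, and we need to know where each one goes.
\begin{itemize}
\item[-] The curves $x_i=s$, where $s$ is a cusp of $U$. The image of an inertia subgroup in $\pi(U)\times\pi(U)$ determines $i$ and $s$. So this curve is matched with $x_i=s'$, where $s'$ is the cusp of $U'$ corresponding to $s$.
\item[-] The components of $U\times_XU$. All conjugates of $I_\Delta$ lie in $\pi(M_\beta)$, and by lemma~\ref{lem-sync}(i) their conjugacy classes in $\pi(M_\beta)$ are in bijection with these components. The class of $I_\Delta$ belongs to the diagonal of $U$. So the diagonal is matched with the diagonal, and the other components with the other components.
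\item[-] The divisors over the exceptional curves. Each is centered at a pair of cusps $(s_1,s_2)$, which can again be read off from the image of its inertia subgroup in $\pi(U)\times\pi(U)$. Near a cusp $s$ the map $\beta$ has the form $x\mapsto x^e$. So there is exactly one such divisor $E_s$ centered at $(s,s)$, the exceptional curve of the ordinary blow-up. It is matched with $E_{s'}$.
\end{itemize}
Now $j\times j$ makes $M_\beta$ an open subvariety of $M$. The induced map $\pi(M_\beta)\to\pi(M)$ is onto. Its kernel is normally generated by the inertia subgroups of the curves $x_i=s$ with $s\notin\{0,1,\infty\}$ and of the non-diagonal components of $U\times_XU$. The same holds for $\beta'$. Therefore $\alpha_\beta$ descends to an automorphism $\alpha'$ of $\pi(M)$. Under this open inclusion, all ten boundary divisors of $\overline M$ occur in the list above, and we conclude that $\alpha'$ is inertial. Projecting to $x_1$ shows that $\bar\alpha'=\sigma[\beta]$.

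\emph{Localizing.} Let $e$ be the ramification index of $\beta$ at $0$. In the coordinate $z=x_1/x_2$, the part of $E_0$ which lies on no other boundary divisor is
\[ E_0^\circ=\PP^1\smin(\{0,\infty\}\cup\mu_e). \]
The cover $\beta\times\beta$ maps it by $z\mapsto z^e$ to the open part of the exceptional curve over $(\beta(0),\beta(0))$. By lemma~\ref{lem-sync} applied to $\alpha$, the isomorphism which $\alpha_\beta$ induces on $\pi(E_0^\circ)$ is therefore a lift of $\sigma$ across $z\mapsto z^e$. On the other hand, $j\times j$ maps $E_0^\circ$ by the inclusion to the open part of the exceptional curve over $(0,0)$. There $\alpha'$ induces $\bar\alpha'$, by the same lemma. Hence
\[ \sigma[\beta]=\bar\alpha'=\sigma[z\mapsto z^e]. \]
This proves the proposition when $e=1$. In particular it holds for the Belyi map $z\mapsto(1-z)^e$, for any $e$. But $\sigma[z\mapsto z^e]$ is conjugate to $\sigma[z\mapsto(1-z)^e]$ by an element of $\Sigma_3$, and $\sigma$ commutes with $\Sigma_3$. So $\sigma[z\mapsto z^e]=\sigma$ as well. \qed

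\section{Removing all the points} \label{sec-tower}
We keep $\sigma\in\GTh$ fixed. In the next statement, open subsets of the line have the geometric generic point as their base point.

\begin{prop} \label{prop-tower} There exist finite sets $\{0,1,\infty\}=S_0\subset S_1\subset\cdots$ with union $\PP^1(\Qb)$, an injective map $\iota\co\PP^1(\Qb)\to\PP^1(\Qb)$ fixing $0,1,\infty$, and isomorphisms
\[ \varphi_k\co\pi(U_k)\lra\pi(U_k'),\qquad U_k=\PP^1\smin S_k,\quad U_k'=\PP^1\smin\iota(S_k), \]
with the following properties.
\begin{itemize}
\item[(i)] $\varphi_0$ represents $\sigma$, and $\varphi_{k+1}$ covers $\varphi_k$ with respect to the inclusions.
\item[(ii)] Each $\varphi_k$ is a lift of $\sigma$ across a finite \'etale map $\beta_k\co U_k\to X$, and it matches the cusp $a\in S_k$ with the cusp $\iota a$.
\end{itemize}
\end{prop}

\proof Enumerate $\PP^1(\Qb)$ as $a_0,a_1,\dots$ and let $\beta_0$ be the identity. Suppose that we have a Belyi map $\beta_k$ with $U_k=\beta_k^{-1}(X)$, its transform $\beta_k'\co U_k'\to X$, and a representative $\sigma_k$ of $\sigma$ which restricts to $\varphi_k$. By Belyi's theorem \cite{Belyi} there is a Belyi map $\gamma$ which takes $\beta_k(a_k)$ into $\{0,1,\infty\}$. Put $\beta_{k+1}=\gamma\beta_k$, so that $a_k\in S_{k+1}$.

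Let $V=\gamma^{-1}(X)$, and let $j\co V\to X$ and $j'\co V'\to X$ be the inclusions, as in section~\ref{sec-lifting}. By proposition~\ref{prop-lift} there is a lift $\psi\co\pi(V)\to\pi(V')$ of $\sigma$ such that $j'_*\psi=\sigma_kj_*$. We can have strict equality here because $j'_*$ is onto. Since $U_{k+1}=\beta_k^{-1}(V)$, the subgroup $\pi(U_{k+1})$ of $\pi(V)$ is the preimage of $\pi(U_k)$ under $j_*$. Its image under $\psi$ is thus the preimage of $\pi(U_k')$ under $j'_*$. That is the fundamental group of
\[ U_{k+1}':=(\beta_k')^{-1}(V')\subset U_k'. \]
Let $\varphi_{k+1}$ be the restriction of $\psi$. It is a lift of $\sigma$ across $\beta_{k+1}$, and it covers $\varphi_k$. Hence its matching of cusps extends that of $\varphi_k$, and we let $\iota$ be the union of these matchings. After changing to the generic base points, we restore strict compatibility by adjusting the $\varphi_k$ one after another by inner automorphisms. \qed

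\medskip
Let $t\co Z\to X$ be a connected finite \'etale cover, and let $t'\co Z'\to X$ be its transform under $\varphi_0$. Write $\overline Z$ and $\overline Z{}'$ for the smooth compactifications. Put $Z_k=t^{-1}(U_k)$ and $Z_k'=(t')^{-1}(U_k')$. The $\varphi_k$ restrict to compatible isomorphisms $\pi(Z_k)\to\pi(Z_k')$, which are lifts of $\sigma$ across $\beta_kt$. Every point of $\overline Z(\Qb)$ is a cusp of some $Z_k$, so we obtain a map
\begin{equation} \label{eqn-points} \overline Z(\Qb)\lra\overline Z{}'(\Qb),\qquad z\mapsto z'. \end{equation}
It lies over $\iota$, is bijective on each fiber and preserves ramification indices. It commutes with maps between covers, including deck transformations.

Let $A$ be $\mu_m$ or $\ZZ_p(1)$. A class $c\in H^1(Z_k,A)$ is a homomorphism $\pi(Z_k)\to A$, and we define
\[ c'=\lambda\cdot c\circ\varphi_k^{-1}\in H^1(Z_k',A). \]
The operation $c\mapsto c'$ is linear. It commutes with increasing $k$, with reduction of coefficients and with pullback along $t$. The factor $\lambda$ ensures that the residue of $c'$ at $z'$ equals the residue of $c$ at $z$. From now on we increase $k$ whenever necessary, without comment.

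Write $\kappa(f)$ for the Kummer class of a function $f$. For distinct points $a,b$ of the line, let $\kappa(a,b)$ be the Kummer class of a function with divisor $[a]-[b]$. In genus zero a class is determined by its residues, and therefore
\begin{equation} \label{eqn-kummer} \kappa(a,b)'=\kappa(\iota a,\iota b). \end{equation}

\section{Fixed points and supports} \label{sec-support}
We recall the definition of the tempered fundamental group of a smooth variety $V$; see \cite{Andre} and \cite[Ch.~III]{AndreBook}. For a connected finite \'etale Galois cover $W\to V$, let $W^\infty$ be the universal topological cover of $W^\an$. Then
\[ \pi^\tp(V)=\lim_W\Gal(W^\infty/V^\an), \]
an inverse limit of discrete groups. It is functorial in $V$. A point $x\in V^\an$, with completed residue field $\sH(x)$, determines up to conjugation a continuous homomorphism from the absolute Galois group of $\sH(x)$ to $\pi^\tp(V)$. The image $D_x$ is compact, and it maps onto the stabilizer in $\Gal(W/V)$ of a point over $x$.

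\begin{lem} \label{lem-tempered} Let $n\ge4$ and let $f\co M_{0,n}\to M_{0,4}=X$ be a forgetful map. Suppose that $\alpha$ is an automorphism of $\pi^\tp(M_{0,n})$ whose profinite completion induces an automorphism $\sigma$ of $\pi(X)$ through $f$. Then $\sigma$ respects elliptic subgroups.
\end{lem}

\proof Let $x\in X^\an$. The fiber of $f$ over $x$ is an open subvariety of an affine space over $\sH(x)$, so it contains a point $y$ with $\sH(y)=\sH(x)$. We may assume that $f_*(D_y)=D_x$. The subgroup $f_*\alpha(D_y)$ of $\pi^\tp(X)$ is compact, and its image in $\pi(X)$ is the image of $D_x$ under $\sigma$.

For any $W'$, this subgroup has finite image in $\Gal((W')^\infty/X^\an)$. The space $(W')^\an$ deformation retracts onto its skeleton, a graph which is invariant under all automorphisms \cite[Ch.~4]{Berkovich}. The preimage of the skeleton in $(W')^\infty$ is a tree, and a finite group acting on a tree has a fixed point. So the image of $\sigma(D_x)$ in $\Gal(W'/X)$ is elliptic. Every elliptic subgroup of $\Gal(W/X)$ is conjugate to a subgroup of the image of some $D_x$. Thus $\sigma$ takes elliptic subgroups to elliptic subgroups, and the same argument applies to $\sigma^{-1}$. \qed

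\begin{defn} The \emph{support} of a class $c\in H^1(Y,\mu_m)$ on a curve $Y$ is the set of all $x\in Y^\an$ such that the restriction of $c$ to $\sH(x)$ is nonzero.
\end{defn}

A support contains no $\CC_p$-points, so it does not change when points are removed from $Y$. If $c$ factors through $\Gal(W/Y)$, then $x$ is in the support if and only if $c$ is nonzero on the stabilizer of a point of $W^\an$ over $x$.

\emph{From here on we assume that $\sigma\in\GTh$ respects elliptic subgroups.}

\begin{lem} \label{lem-meet} Let $c_i\in H^1(Z_k,\mu_{m_i})$ be finitely many classes. The supports of the $c_i$ have a common point if and only if the supports of the $c_i'$ have a common point.
\end{lem}

\proof View $Z_k$ as a finite \'etale cover of $X$ by means of $\beta_kt$. Choose a Galois cover $W$ of $X$ which dominates $Z_k$ and is so large that all $c_i$ factor through $\Gal(W/Z_k)$. The supports have a common point if and only if $\Gal(W/Z_k)$ contains an elliptic subgroup on which every $c_i$ is nonzero. This condition is preserved in both directions, because $\pi(Z_k)\to\pi(Z_k')$ is a lift of $\sigma$. \qed

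\medskip
Let $v$ be the valuation with $v(p)=1$, and fix a prime $\ell\ne p$. For a coordinate $u$ and a rational number $s$, let $\eta_s$ be the Gauss point of the closed disk $v(u)\ge s$.

\begin{lem} \label{lem-segment} Let $b\in\Qb^\times$ and $r=v(b)$. The support of $\kappa(u/(u-b))$ mod $\ell$ is contained in the disk $v(u)\ge r$, and it contains $\eta_s$ for all rational $s\ge r$. The support of $\kappa(u)$ mod $\ell$ contains $\eta_s$ for all rational $s$.
\end{lem}

\proof At a point $x$ outside the disk, $(u-b)/u$ is congruent to $1$ modulo the maximal ideal, so it is an $\ell$-th power in $\sH(x)$. The residue field of $\sH(\eta_s)$ is a rational function field. In the stated ranges, both functions are constant multiples of units whose reductions have a simple zero. So they are not $\ell$-th powers. \qed

\section{Zeros of differentials} \label{sec-zeros}
For a smooth rigid space $V$ over $\CC_p$ there is a natural $\ZZ_p$-linear map
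\[ H^1(V,\ZZ_p(1))\lra H^0(V,\Omega^1),\qquad c\mapsto\omega_c, \]
such that $\omega_{\kappa(g)}=dg/g$ for every invertible function $g$. This is the Hodge--Tate map; see \cite[Prop.~3.23 and Lem.~3.24]{Scholze}. We apply it to an affine curve $Y$ with compactification $\overline Y$. Suppose that $c$ has residue $m\in\ZZ_p$ at a cusp, and let $u$ be a rational function with a simple zero there. Then $c-m\kappa(u)$ extends over the cusp, so $\omega_c-m\,du/u$ is regular there. By GAGA, $\omega_c$ is therefore a rational differential form on $\overline Y_{\CC_p}$. It is regular wherever the residue of $c$ is zero.

\begin{lem} \label{lem-local} Suppose that $c\in H^1(Y,\ZZ_p(1))$ has residue zero at $y\in\overline Y(\Qb)$. Then on a small closed disk about $y$ we have $c=\kappa(g)$ for an invertible analytic function $g$ with $g(y)=1$.
\end{lem}

\proof The class extends over $y$. Take a closed disk about $y$ on which it is defined, with coordinate $u$ scaled so that the disk is $v(u)\ge0$. Line bundles on the disk are trivial, so $c$ mod $p^m$ is the Kummer class of a unit $g_m$. We can arrange that $g_m(y)=1$ and $g_{m+1}=g_mw_m^{p^m}$ with $w_m(y)=1$. The coefficients of the unit $w_m$ are integral, so $v(w_m-1)\ge2$ on the subdisk $v(u)\ge2$. There the product $g=g_1\prod_mw_m^{p^m}$ converges, and $g/g_m$ is a $p^m$-th power for every $m$. \qed

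\begin{defn} \label{defn-nu} Let $t\co\overline Y\to\PP^1$ be a finite map which is \'etale over $a\in\Qb$, and let $y\in t^{-1}(a)$. Fix a class $\varepsilon\in H^1(Y,\mu_\ell)$ which has residue $1$ at $y$ and residue $0$ at the other points over $a$. Let $c\in H^1(Y,\ZZ_p(1))$ have residue zero at $y$. For $b\in\Qb\smin\{a\}$, let $\nu(b,c)$ be the least $m\ge1$ such that the supports of the three classes
\[ t^*\kappa(a,b)\bmod\ell,\qquad \varepsilon,\qquad c\bmod p^m \]
have a common point. If there is no such $m$, put $\nu(b,c)=\infty$.
\end{defn}

When $b$ is close to $a$, the first class confines us to a small neighborhood of $t^{-1}(a)$, and the second selects the part near $y$. So $\nu(b,c)$ measures how far $c$ splits there.

\begin{lem} \label{lem-estimate} There are constants $R$ and $C$, independent of $b$, such that the following hold with $r=v(b-a)$.
\begin{itemize}
\item[(i)] If $\omega_c(y)\ne0$, then $\nu(b,c)\le\max(r,R)+C$.
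\item[(ii)] If $r\ge R$, then $\nu(b,c)\ge r-C$. If in addition $\omega_c(y)=0$, then $\nu(b,c)\ge2r-C$.
\end{itemize}
\end{lem}

\proof Put $u=t-a$. A finite \'etale cover splits over a small enough disk about a $\CC_p$-point. Using this and lemma~\ref{lem-local}, we can choose an integer $R$ so large that:
\begin{itemize}
\item[-] the region $v(u)\ge R$ in $\overline Y{}^\an$ is a disjoint union of disks, each with coordinate $u$, and $\varepsilon$ is trivial on those which do not contain $y$;
\item[-] on the disk $B$ containing $y$ we have $\varepsilon=\kappa(u)$ mod $\ell$ and $c=\kappa(g)$, where $g=1+a_1u+a_2u^2+\cdots$ and $v(g-1)\ge2$.
\end{itemize}
Let $\partial=u\,d/du$. We have $\omega_c(y)=0$ if and only if $a_1=0$. If $a_1\ne0$, we take $R$ so large that also $v(\partial g/g)=v(a_1)+s$ at $\eta_s\in B$ for all $s\ge R$.

For (i), let $s=\max(r,R)$. By lemma~\ref{lem-segment}, the point $\eta_s\in B$ lies in the first two supports. The derivation $\partial$ does not increase the Gauss norm on polynomials. Hence it extends continuously to $\sH(\eta_s)$, and $v(\partial w/w)\ge0$ for all nonzero $w$ in that field. If $g=w^{p^m}$, it follows that $v(a_1)+s=v(\partial g/g)\ge m$. So $\eta_s$ lies in the third support as soon as $m>s+v(a_1)$.

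For (ii), lemma~\ref{lem-segment} shows that a common point $x$ of the first two supports lies in $B$ and satisfies $v(u)\ge r$. Put $i=2$ if $a_1=0$, and $i=1$ in general. Then $v(g-1)\ge2+i(r-R)$ at $x$. An element $w$ of a complete field with $v(w-1)>m+1/(p-1)$ is a $p^m$-th power. So $x$ is not in the third support when $m\le i(r-R)$. \qed

\begin{prop} \label{prop-zeros} Let $t\co Z\to X$ be a connected finite \'etale cover and let $z\in\overline Z(\Qb)$. Suppose that $t\co\overline Z\to\PP^1$ is \'etale over $t(z)$, and that $c\in H^1(Z_k,\ZZ_p(1))$ has residue zero at $z$. Then
\[ \omega_c(z)=0\quad\Longleftrightarrow\quad\omega_{c'}(z')=0. \]
\end{prop}

\proof Put $a=t(z)$. If $a=\infty$, we replace the coordinate on the line by its inverse on both sides, which is harmless because $\iota$ fixes $0$ and $\infty$. So assume that $a$ is finite. Let $\varepsilon$ be the Kummer class mod $\ell$ of a rational function which has a simple zero at $z$ and is invertible at the other points over $a$. Then $(t',z',\varepsilon')$ also satisfies the conditions of definition~\ref{defn-nu}. Write $\nu'$ for the resulting function. By lemma~\ref{lem-meet} and~\eqref{eqn-kummer},
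\begin{equation} \label{eqn-nu} \nu(b,d)=\nu'(\iota b,d') \end{equation}
for all $b\ne a$ and all classes $d$ with residue zero at $z$.

Put $b_n=a+p^n$ and $r_n=v(\iota b_n-\iota a)$. We first calibrate with the class $d=t^*\kappa(a+1,\infty)$. By~\eqref{eqn-kummer}, both $\omega_d(z)$ and $\omega_{d'}(z')$ are nonzero. Lemma~\ref{lem-estimate} on $Z$ gives $\nu(b_n,d)=n+O(1)$. By~\eqref{eqn-nu} and part (i) of the lemma on $Z'$, it follows that $r_n\to\infty$. Both parts together then give $\nu'(\iota b_n,d')=r_n+O(1)$. Therefore
\[ r_n=n+O(1). \]
Now apply the lemma to $c$ and $c'$. It shows that $\omega_c(z)\ne0$ if and only if $\nu(b_n,c)-n$ is bounded above. It also shows that $\omega_{c'}(z')\ne0$ if and only if $\nu'(\iota b_n,c')-n$ is bounded above. By~\eqref{eqn-nu} these are the same condition. \qed

\section{From points to functions} \label{sec-functions}
We first apply proposition~\ref{prop-zeros} to the line itself.

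\begin{prop} \label{prop-field} The map $\iota$ is the restriction of an element $\tau\in G_p$.
\end{prop}

\proof Take finitely many $a_i\in\Qb^\times$ and $n_i\in\ZZ_p$. The differential form of the class $\sum n_i\kappa(a_i,0)$ vanishes at $\infty$ if and only if $\sum n_ia_i=0$. The form of $\sum n_i\kappa(a_i,\infty)$ vanishes at $0$ if and only if $\sum n_i/a_i=0$. So proposition~\ref{prop-zeros} and~\eqref{eqn-kummer} give
\begin{align}
\textstyle\sum n_ia_i=0\quad&\Longleftrightarrow\quad\textstyle\sum n_i\,\iota(a_i)=0, \label{eqn-add}\\
\textstyle\sum n_i/a_i=0\quad&\Longleftrightarrow\quad\textstyle\sum n_i/\iota(a_i)=0. \label{eqn-inv}
\end{align}
The field $\Qb_p$ is spanned over $\QQ_p$ by $\Qb$. By~\eqref{eqn-add}, $\iota$ extends to a $\QQ_p$-linear map $\tau\co\Qb_p\to\Qb_p$ with $\tau(1)=1$. We finish as in Hua's theorem on additive maps which preserve inverses. For $a\in\Qb\smin\{0,1\}$, apply~\eqref{eqn-inv} to the identity
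\[ \frac1a+\frac1{1-a}=\frac1{a-a^2}\,. \]
This gives $\tau(a-a^2)=\tau(a)(1-\tau(a))$, so that $\tau(a^2)=\tau(a)^2$. By polarization $\tau$ is multiplicative on $\Qb$, hence on $\Qb_p$. A $\QQ_p$-algebra endomorphism of $\Qb_p$ is an automorphism. \qed

\medskip
In particular $\iota$ is bijective, and so are the maps~\eqref{eqn-points}.

\begin{prop} \label{prop-functions} Let $t\co Z\to X$ be a connected finite \'etale cover. For every $f\in\Qb(Z)$ there is a unique $f^\sigma\in\Qb(Z')$ such that
\[ f^\sigma(z')=\tau(f(z)) \]
for all but finitely many $z\in Z(\Qb)$. The map $f\mapsto f^\sigma$ is an isomorphism of fields. It agrees with $\tau$ on $\Qb$ and takes $t$ to $t'$.
\end{prop}

\proof Uniqueness is clear. The functions $f$ for which $f^\sigma$ exists form a subfield $K$ of $\Qb(Z)$ containing $\Qb(t)$, and $f\mapsto f^\sigma$ is a homomorphism on $K$.

Let $g\in\Qb(Z)$ be nonconstant. Choose $k$ so that $g$ is invertible on $Z_k$, and let $c=\kappa(g)\in H^1(Z_k,\ZZ_p(1))$. We do not know yet that $c'$ is a Kummer class, but it has a differential form in any case. Put
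\[ F_g=\frac{\omega_c}{dt}=\frac{dg}{g\,dt}\in\Qb(Z),\qquad F'=\frac{\omega_{c'}}{dt'}\in\CC_p(Z'). \]
We claim that $F'(z')=\tau(F_g(z))$ for every $z\in Z_k(\Qb)$. If $F_g(z)=0$, this is proposition~\ref{prop-zeros}. Otherwise let $a=t(z)$ and define $b\in\Qb$ by
\[ \frac1{a-b}=F_g(z). \]
The class $c-t^*\kappa(b,\infty)$ has residue zero at $z$, and its differential form vanishes there. By proposition~\ref{prop-zeros}, the form of $c'-(t')^*\kappa(\tau b,\infty)$ vanishes at $z'$. This says that
\[ F'(z')=\frac1{\tau a-\tau b}=\tau(F_g(z)), \]
as claimed. In particular $F'$ has algebraic values at infinitely many algebraic points. So it is invariant under $\mathrm{Aut}(\CC_p/\Qb)$ and belongs to $\Qb(Z')$.

We have shown that $F_g\in K$ for every nonconstant $g$. Since $F_g/F_{g-1}=(g-1)/g$, it follows that $g\in K$. Hence $K=\Qb(Z)$. The homomorphism $f\mapsto f^\sigma$ is onto because $t$ and $t'$ have the same degree. \qed

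\proof[Proof of theorem~\ref{thm-main}] The group $G_p$ acts continuously on $\CC_p$, and hence by outer automorphisms on $\pi^\tp(X)$. So (a) implies (b). Lemma~\ref{lem-tempered} with $n=4$ shows that (b) implies (c).

Assume (c). Let $L$ be the maximal extension of $\Qb(t)$ unramified outside $\{0,1,\infty\}$, so that $\pi(X)=\Gal(L/\Qb(t))$. Then $L$ is the union of the fields $\Qb(Z)$, where $Z$ runs through the Galois covers, and it is also the union of the fields $\Qb(Z')$. The maps~\eqref{eqn-points} commute with maps between covers, and they satisfy $(\gamma z)'=\varphi_0(\gamma)z'$ for $\gamma\in\pi(X)$. Therefore the isomorphisms of proposition~\ref{prop-functions} fit together to give an automorphism $\tilde\tau$ of $L$ with
\[ \tilde\tau\gamma\tilde\tau^{-1}=\varphi_0(\gamma)\qquad\text{for all }\gamma\in\pi(X). \]
This automorphism fixes $t$ and agrees with $\tau$ on $\Qb$. By the definition of the outer Galois action, the class $\sigma$ of $\varphi_0$ is the image of $\tau\in G_p$. \qed

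\proof[Proof of corollary~\ref{cor-main}] Hoshi, Minamide and Mochizuki \cite{HMM} have shown that $\Out\,\pi(M_{0,n})=\GTh\times\Sigma_n$ for $n\ge5$. Here $\GTh$ acts in the standard way, which extends the Galois action and is compatible with the forgetful maps to $X$. The subgroup $G_p\times\Sigma_n$ acts on $\pi^\tp(M_{0,n})$. Conversely, suppose that $(\sigma,g)$ is induced by an automorphism of $\pi^\tp(M_{0,n})$. Then so is $(\sigma,1)$. By lemma~\ref{lem-tempered}, $\sigma$ respects elliptic subgroups, and by theorem~\ref{thm-main} it belongs to $G_p$. \qed

\end{document}
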